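\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Y}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}

\title{The generic unitary dual of simply-laced real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible unitary representations with a Whittaker model of all quasi-split real reductive groups with simply-laced root system. The new cases are \(E_6,E_7,E_8\) and the even spin groups. Unitarity is decided by Yu's cells for the centralizer of the tempered part of the Langlands parameter, together with one parity condition. The rule fails on exactly two cells, both for split \(E_8\). One of them is an open simplex of unitary representations, none of which is unitarily induced. The proof uses no computer calculation.
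\end{abstract}

\maketitle

\section*{Introduction}

Ciubotaru \cite{Ci} showed that the irreducible unitary spherical principal series of a Chevalley group are parametrized by one set of alcoves, Yu's cells, over the real numbers and over all nonarchimedean local fields. These are the unramified members of the \emph{generic} unitary dual, which consists of all irreducible unitary representations with a Whittaker model and contains the local components of globally generic cusp forms. We determine this whole dual for simply-laced real groups.

Let \(G\) be a quasi-split real reductive group and \(\fg\) the Lie algebra of its dual group. Write a Langlands parameter as \(\phi=\phi_0|\cdot|^\nu\), with \(\phi_0\) tempered and \(\nu\) a hyperbolic element of the centralizer \(\fs\subset\fg\) of \(\phi_0\). Let \(\pi(\phi)\) be the Langlands quotient obtained from the generic member of the tempered packet. Every generic irreducible representation has this form. Let \(\Y(\fs)\) be the union of the Weyl conjugates of Yu's cells for the root system of \(\fs\). Put \(\rho_k=\operatorname{Ind}_{\mathbb C^\times}^{W_{\mathbb R}}(z/\bar z)^{k/2}\), and let \(b(\phi)\) be the number of eigenvalues of \(\nu\) greater than \(3/2\) on the multiplicity space of \(\rho_1\) in \(\operatorname{Ad}\circ\phi_0\). Consider the condition
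\[
 \nu\in\Y(\fs)\quad\text{and}\quad b(\phi)\text{ is even}. \tag{U}
\]

\medskip
\noindent\textbf{Theorem A (classification).}
\emph{Suppose that the derived group of \(G\) is absolutely simple and simply laced, and that \(\pi(\phi)\) is generic. Then \(\pi(\phi)\) is unitary if and only if \textup{(U)} holds, with two exceptions for split \(E_8\). The cell \(\Omega_-\) of \textup{(4.4)} satisfies \textup{(U)} and is not unitary. The cell \(\Omega_+\) below is unitary and does not satisfy \textup{(U)}.}

\medskip
Cells are taken up to conjugacy. In split \(E_8\), take the Levi subgroup of type \(4A_1\) and its discrete series whose infinitesimal character is \(1\) on the four positive coroots. Then \(\fs=\mathfrak{sp}_8\), with roots \(\pm2\nu_i\) and \(\pm\nu_i\pm\nu_k\).

\medskip
\noindent\textbf{Theorem B (an isolated family).}
\emph{The representations induced from this discrete series are irreducible and unitary on the simplex}
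\[
 \Omega_+:\qquad \nu_1+\nu_4<1,\qquad \nu_2+\nu_3<1<\nu_1+\nu_3,\qquad
 |\nu_1+\nu_2-\tfrac32|<\nu_4 .
\]
\emph{None of them is unitarily induced from a proper parabolic subgroup.}

\medskip
For general linear groups Theorem A is due to Vogan \cite{V4}, and for unitary and special orthogonal groups to Lapid, Mui\'c and Tadi\'c \cite{LMT}. We use their results. The spherical case is in \cite{Ba,BC,Ci}, and nonspherical principal series are compared with Hecke algebras in \cite{BCP}. Induction from maximal parabolic subgroups is treated in \cite{BK}. The algorithm of \cite{ALTV} can test any one representation.

The closest earlier classification is the \(p\)-adic one of Barbasch and Ciubotaru \cite{BC}. It also has exceptions, including an additional unitary region for the orbit \(4A_1\) in \(E_8\). That region suggested \(\Omega_+\), but our proof does not use it. We do not treat groups with multiple bonds. Among these, \cite{LMT} and \cite{V5} leave \(F_4\) and the genuine representations of odd spin groups.

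The proof is an induction which stays inside the generic dual. A cell that meets a reflection hyperplane is decided by a Levi subgroup. Any other cell is called an \emph{island}. On each facet of a unitary island, the generic constituent is unitary and has a longer discrete parameter, so it is known by induction. When the real roots are mutually orthogonal, this confines the island to a small box or forces it to be \(\Omega_+\). Otherwise we slide along a suitable facet, through corners like those in Yu's two-wall move, until we reach a reflection hyperplane.

Sections 1--3 contain the general tools and Section 4 describes the families of \(E_8\). Sections 5 and 6 determine the islands. Section 7 proves Theorem B.

\section{Yu's cells}

Let \(\fs\) be reductive with no factor \(G_2\). The set \(\Y(\fs)\) consists of the real \(\nu\) for which the spherical principal series of the equal-parameter graded Hecke algebra is irreducible and unitary. It is a product over the simple factors, and its points are conjugate to their negatives. We take the following from \cite{Ci}; see also \cite{Ba,BC,LMT}.

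\begin{enumerate}
\item[(Y1)] Suppose that no root has value \(1\) on \(\nu\), and that \(\nu\) is conjugate to \(-\nu\) in a Levi subalgebra \(\fs_1\). Then \(\nu\in\Y(\fs)\) if and only if \(\nu\in\Y(\fs_1)\).
\item[(Y2)] Suppose that \(-1\in W(\fs)\). Each component of \(\Y(\fs)\) meets a Weyl chamber in an alcove or not at all. These alcoves arise from the fundamental one by Yu moves in long roots. Hence an even number of roots exceed \(1\), and each component is invariant under a long-root reflection in each factor. In types \(B_{2k},C_k,F_4\), the set \(\Y\) equals that of the subsystem of long roots.
\item[(Y3)] In type \(C_k\) the condition is \(|x_i|<1/2\). In types \(B_k\) and \(D_k\), a Hermitian point on no wall belongs to \(\Y\) exactly when all \(|x_i|<1\) and the following holds: if the \(|x_i|\) are listed by increasing distance from \(1/2\), those in even places are less than \(1/2\).
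\end{enumerate}
Thus \(\Y(B_1)=(-1,1)\). For \(1>x_1>x_2>x_3>0\), the two cells of \(\Y(B_3)\) are
\[
 x_1+x_2<1\qquad\text{and}\qquad x_2+x_3<1<x_1+x_3. \tag{1.1}
\]

\begin{lemma}[cubes]\label{cube}
Every \(\nu\in\Y(\fs)\) has the form \(\sum t_i\beta_i^\vee\), with mutually orthogonal roots \(\beta_i\) and \(|t_i|<1/2\). If \(\fs\) is the fixed algebra of an involution of a reductive algebra \(\fl\), then all eigenvalues of \(\nu\) on \(\fl\) are less than \(2\).
\end{lemma}

\begin{proof}
By (Y1), assume that \(\fs\) is simple and \(-1\in W(\fs)\). In the classical types, pair consecutive coordinates in (Y3). Type \(F_4\) reduces to \(D_4\).

In types \(E_7\) and \(E_8\) there are \(135\) and \(2025\) orthogonal bases of roots, taken up to signs. Count those on which all \(|\beta_i(\nu)|<1\). In the fundamental cell this number is odd. The two roots added in a Yu move differ by a simple root \(\alpha\), and both cells are invariant under \(s_\alpha\). Modulo \(2\) we may therefore count only the \(s_\alpha\)-stable bases. These contain \(\alpha\), and so contain neither added root. The count thus remains odd. Such bases resemble Herb's two-structures \cite{He}.

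The nonzero weights \(\chi\) of a Cartan subalgebra of \(\fs\) on \(\fl\) form a root system. Bessel's inequality gives \(\sum_i|\langle\chi,\beta_i^\vee\rangle|\le4\), which proves the last assertion.
\end{proof}

\section{Families, walls, and reduction to islands}

Fix a Whittaker datum. Let \(I(\phi)\) be the standard module with quotient \(\pi(\phi)\). Let \(d(\phi)\) be the order of the pole of \(L(s,\operatorname{Ad}\circ\phi)\) at \(s=1\). This is the codimension of the orbit of \(\phi\) in the parameter space of \cite{ABV}. We use four standard results.

\begin{enumerate}
\item[(L1)] The module \(I(\phi)\) has one generic constituent, which belongs to the open orbit. The conditions \(d(\phi)=0\), \(I(\phi)\) irreducible, and \(\pi(\phi)\) generic are equivalent \cite{Ko,V1,SV,ABV}.
\item[(L2)] The other constituents of \(I(\phi)\), besides \(\pi(\phi)\), have parameters \(\phi'\) whose orbits contain \(\phi\) in their boundary. For each such \(\phi'\), the module \(\pi(\phi')\) occurs, and \(|\nu'|<|\nu|\). A constituent with parameter \(\phi'\) has Jantzen level congruent to \(d(\phi)-d(\phi')\) modulo \(2\) \cite{ABV,BB,ALTV}.
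\item[(L3)] If \(\pi(\phi)\) is generic and unitary, then \(\nu\) is conjugate to \(-\nu\) under \(W(\fs)\). Otherwise a Hermitian form, if there is one, takes both signs on the lowest \(K\)-types \cite{KZ,V2}.
\item[(L4)] Cohomological induction preserves and reflects unitarity in the good range. In any range it preserves the signature on bottom-layer \(K\)-types \cite{V3,KV}.
\end{enumerate}

A \emph{family} consists of the modules \(I(\nu)=\operatorname{Ind}_{MAN}^G(\delta\otimes\nu)\), \(\nu\in\fa\), for a fixed generic limit of discrete series \(\delta\). We ignore the split center of \(G\), and write the infinitesimal character as \(\mu+\nu\). Let \(\theta\) be the Cartan involution, so that \(\fa\) is its \((-1)\)-eigenspace. Roots are those of \(\fg\) and have squared length \(2\). Put \(\bar\gamma=-\theta\gamma\). Let \(\fl\) be the centralizer of \(\mu\). Then \(\fs\) is a symmetric subalgebra of \(\fl\).

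A \emph{weight} is a nonzero restriction \(\beta=(\gamma+\bar\gamma)/2\) of a root to \(\fa\). For complex \(\gamma\), we call \(\beta\) a \emph{T-weight}, a \emph{P-weight}, or a \emph{half-root} according as \(|\beta|^2\) is \(3/2\), \(1\), or \(1/2\). Let \(m(\beta)\) be the least value of \(|\gamma(\mu)|\) over the roots restricting to \(\beta\). A real root is \emph{odd} if it is a root of \(\fs\), and \emph{even} otherwise. When the infinitesimal character is real, the poles of the \(L\)-function give the following \emph{walls}, of \emph{level} \(j\ge1\):
\[
 \beta(\nu)=m(\beta)+j\quad(\beta\text{ complex}),\qquad
 \alpha(\nu)=j\quad(\alpha\text{ real},\ j\text{ of the parity of }\alpha). \tag{2.1}
\]
If \(\alpha/2\) is a half-root, then \(\alpha\) is odd exactly when \(m(\alpha/2)\notin\mathbb Z\). So the walls of \(\alpha/2\) are among those of \(\alpha\), and we regard them as real. The walls cut \(\fa\) into \emph{cells}. A wall is \emph{crossed} on a cell if it separates that cell from \(0\). It is \emph{simple} if \(d=1\) at its general point.

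At a general point of a wall \(H\), the parameter \(\phi_H(\nu)\) of the generic constituent is obtained by a Cayley transform or a cross action. Choose \(\gamma\) over \(\beta\) with \(\gamma(\mu)=m=m(\beta)\). The new parameter is given by
\[
\begin{array}{l|l|l|l}
 &\mu'&\nu'&|\mu'|^2-|\mu|^2\\ \hline
 \text{real}&\mu+j\alpha/2&\nu-j\alpha/2&j^2/2\\
 \text{complex}&\mu+j(\gamma-\beta)&\nu-j\beta&2mj+j^2(2-|\beta|^2).
\end{array} \tag{2.2}
\]
Indeed, these parameters have the same infinitesimal character and are generic in the Levi subgroup of \(H\), by (2.1). We call the last column the \emph{cost}, and the family of \(\phi_H\) the \emph{family at \(H\)}. At a real wall, the orthogonal real roots keep their parity. At a complex wall, \(\theta\) is unchanged and the parity of a real root \(\alpha\) changes by \(j\langle\alpha,\beta\rangle\).

Suppose that no T-weight has \(m=0\). The odd roots and the complex weights with \(m=0\) are the nonzero restrictions of the roots of \(\fs\). They form a root system \(\Sigma\), whose reflections lift to \(W(\fs)\) and preserve the family. Their fixed hyperplanes are the \emph{mirrors}. Two points of \(\fa\) conjugate under \(W(\fs)\) are conjugate under \(W(\Sigma)\), since every chamber of \(\Sigma\) lies in a closed chamber of \(\fs\). We call the family \emph{good} if \(-1\in W(\Sigma)\). In a good family the signature is constant on cells, and unitary cells are bounded. An \emph{island} is a cell of a good family which meets no mirror.

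\begin{proposition}[reduction]\label{red}
If Theorem A fails, it fails on an island \(U\) with these properties.
\begin{enumerate}
\item The imaginary roots vanishing on \(\mu\) are mutually orthogonal, and no T-weight has \(m=0\).
\item Theorem A holds for the generic constituents on the facets of \(U\).
\item Either \(G\) is split \(E_8\), or the real roots form an orthogonal basis of \(\fa\), up to signs, and there are no T-weights.
\end{enumerate}
Moreover, Theorem A holds on every cell of that group which meets a mirror.
\end{proposition}

\begin{proof}
The statement is insensitive to isogenies and central extensions. For general linear, unitary and special orthogonal groups it is \cite{V4,LMT}. In types \(A\) and \(D\) we have \(b=0\) on \(\Y(\fs)\) by (Y3), because \(\rho_1\) never links two orthogonal factors of \(\fs\). Take a counterexample of least semisimple dimension. By (L3), \(\nu\) is conjugate to \(-\nu\).

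Start with a discrete series, and make Cayley transforms through the even roots which support the \(R\)-group at \(\nu\). By \cite{KZ}, this writes \(\pi(\phi)\) as an irreducible member of a family whose \(\fa\) is the fixed space of that \(R\)-group. The \(R\)-group preserves a chamber of \(\fs\), so no root of \(\fs\) vanishes on \(\fa\). Hence the singular imaginary roots were all even real roots, and they are mutually orthogonal. If a T-weight had \(m=0\), it would come from a former real root pairing nontrivially with just one singular root. An element of the \(R\)-group would then change the parity of that real root, which is impossible. This proves (1).

Suppose that the family is not good, or that \(\nu\) is on a mirror. Then an involution \(w\in W(\Sigma)\) with a nonzero fixed space sends \(\nu\) to \(-\nu\). Thus \(\pi(\phi)\) is irreducibly and unitarily induced from a Hermitian generic representation of a proper Levi subgroup. One is unitary exactly when the other is. Condition (U) is also the same for both: use (Y1), and pair the weights outside the Levi subgroup by \(-w\). At most one simple factor of the Levi subgroup contributes to \(b\). Minimality now shows that every counterexample lies in an island.

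Both the unitary parameters and those satisfying (U) have bounded \(\nu\). If a simple root is very large on \(\mu\), then (L4) reduces the assertion to a smaller group. So only finitely many \(\mu\) occur in counterexamples. Choose \(|\mu|\) maximal; then (2) follows from (L2).

In type \(D\) we may work with \(\operatorname{GSpin}\). After a twist, the only case not covered by \cite{LMT} has similitude character \(\operatorname{sgn}\). A one-dimensional summand of \(\phi\) would give a general linear factor of \(\fs\), with center in \(\fa\), and the family would not be good. So \(\phi\) is a sum of representations \(\rho_k|\cdot|^{\pm\nu_i}\) and \(\rho_l\). This is the second alternative in (3).

Split \(E_6\) has no good families. If \(-1\) on \(\fa\) came from the Weyl group, a conjugate of \(\fa\) would be fixed by the diagram automorphism. The Levi subgroup would then contain \(2A_2\), and no cuspidal Levi subgroup does. Finally, the other quasi-split \(E_6\), and split \(E_7\), are derived groups of \(\theta\)-stable Levi subgroups of split \(E_8\). Induce cohomologically with a very large central character. In the bounded region concerned, this preserves the walls, the mirrors, unitarity, (U), and properties (1) and (2).
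\end{proof}

From now on \(U\) is an island as in Proposition~\ref{red}, and \(n=\dim\fa\). We show that \(U=\Omega_-\) if \(U\) satisfies (U), and that \(U=\Omega_+\) if \(U\) is unitary. With Section 7, this proves Theorem A.

\section{Necessary conditions on a unitary cell}

Every constituent at a boundary point of a unitary cell is unitary. Proposition~\ref{red}(2) therefore gives our main tool.

\begin{enumerate}
\item[(F)] If \(U\) is unitary, then at a general point of each facet, \(\phi_H(\nu)\) satisfies (U) and is not in \(\Omega_-\), or else it is in \(\Omega_+\).
\end{enumerate}

Define the cost of a \(K\)-type by the same formula as in (2.2), using the tempered representation of which it is a lowest \(K\)-type. Every \(K\)-type of \(I(\phi')\) has at least the cost of \(\phi'\). Equality holds only for lowest \(K\)-types, and these determine \(\phi'_0\) \cite{V2}.

Let \(L\) be the quasi-split \(\theta\)-stable Levi subgroup corresponding to \(\fl\). Then \(I(\nu)\) is cohomologically induced from a summand of a principal series of \(L\). Suppose that \(\mu'=\mu+\xi\), where \(\xi\in[\fl,\fl]\), and that \(\mu'\) and \(\mu\) lie in a common closed chamber. Then the lowest \(K\)-type of a generic standard module with parameter \(\mu'\) is in the bottom layer. Its signature can be computed in \(L\), from rank-one operators for \(SL_2(\mathbb R)\), \(SL_2(\mathbb C)\) and \(SU(2,1)\). The kernels of these operators have cost at least \(1\), except at an odd wall \(\alpha=1\). They have cost at least \(2\), except where a root of \(\fs\) equals \(1\).

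\begin{lemma}[parity]\label{par}
Let \(U\) be a unitary cell.
\begin{enumerate}
\item If a simple factor of \(\fl\) contains no imaginary root, an even number of its odd real roots exceed \(1\) on \(U\).
\item Suppose that all crossed walls are simple. Consider the \(W(\Sigma)\)-orbits containing an odd number of crossed walls. If there are any, then two of those of least cost have conjugate tempered parameters \(\phi'_0\).
\item In split \(E_8\), the sum of \(d\) over the crossed walls is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Crossing a wall changes the sign of the determinant on a \(K\)-type according to the multiplicity of that type in the odd Jantzen layers.

For (1), take the lowest \(K\)-type at an odd wall \(\alpha=1\) of the given factor. It has cost \(1/2\). It is in the bottom layer, since a root outside \(\fl\) has absolute value at least \(1/2\) on \(\mu\) and at most \(1/2\) on \(\alpha/2\). In \(L\), its determinant changes sign exactly at the walls \(\alpha'=1\) of that factor which have the same tempered parameter. Sum over these parameters.

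For (2), the kernel at a simple wall lies in odd layers. It consists of members of the packet of \(\phi_H\), and contains \(\pi(\phi_H)\) once. Conjugate walls give the same \(K\)-character. Apply the determinant to the lowest \(K\)-type of \(\pi(\phi_H)\), for one of the orbits of least cost.

For (3), split \(E_8\) has a unique Whittaker datum. So the nongeneric constituents have smaller Gelfand--Kirillov dimension \cite{Ko,V1}. Up to terms of smaller growth in the \(K\)-types, crossing a wall multiplies the signature by \((-1)^d\), by (L2). The signature is positive at the origin and on \(U\).
\end{proof}

\begin{lemma}[rank one]\label{one}
If \(n=1\), no island is unitary or satisfies \textup{(U)}.
\end{lemma}

\begin{proof}
Let \(\alpha\) be the real root. If it is odd, its factor of \(\fl\) is \(A_1\). Apply Lemma~\ref{par}(1).

If \(\alpha\) is even, then \(m(\alpha/2)=0\), all roots are integral on \(\mu\), and the first wall is \(t=1\), where \(t=\alpha(\nu)/2\). Condition (U) fails beyond it, by Lemma~\ref{cube}. By Proposition~\ref{red}(1), the factor of \(\fl\) containing \(\alpha\) is \(A_2\), \(A_3\), or \(D_4\). Undo the Cayley transforms through the singular roots. Then \(\fs\) has a root with value \(t\), which is respectively a half-root, a P-weight, or a real root.

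Apply the appropriate line of (2.2) to this root at \(t=1\). We obtain a parameter \(\phi'\) of cost \(3/2\), \(1\), or \(1/2\). A count of poles shows that \(d\) drops from \(2,3,5\) to \(1,2,4\). By (L2), the lowest \(K\)-type of \(\pi(\phi')\) has a negative vector just beyond \(t=1\). It is in the bottom layer, because the roots outside \(\fl\) have absolute value at least \(1\) on \(\mu\) and at most \(1\) on \(\mu'-\mu\). Its cost is less than \(2\), so no later rank-one operator of \(L\) is singular on it.
\end{proof}

\section{The families of \(E_8\)}

The real roots have type \(nA_1\) with \(n\le4\), or \(D_4\), \(D_4A_1\), \(D_6\), \(E_7\), \(E_8\). We write \(a_i\) for the values of \(\mu\) on the imaginary \(A_1\)-factors. They are positive integers when no T-weight has \(m=0\).

The lists below come from decomposing the roots under the real and imaginary subsystems. The parities follow from one rule, which expresses that \(\phi_0\) is a homomorphism. Call an imaginary root odd if its value on \(\mu\) is odd. Then among four orthogonal real or imaginary roots spanning a \(D_4\), an even number are odd.

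\subsection*{Real roots \(nA_1\)}
The real roots are \(\pm2\nu_i\), the half-roots are \(\pm\nu_i\), and the P-weights are \(\pm\nu_i\pm\nu_k\). For \(n=3,4\) there are T-weights \(\pm\nu_i\pm\nu_k\pm\nu_l\).

For \(n=3\) the imaginary roots form \(D_4A_1\), and the T-weights have \(m=a/2\). The values of \(\mu\) over the three kinds of P-weights are the weights of the three eight-dimensional representations of \(D_4\).

For \(n=4\) the imaginary roots form \(4A_1\). With \(\{h,i,k,l\}=\{1,2,3,4\}\),
\[
 m(\pm\nu_h\pm\nu_i\pm\nu_k)=\tfrac12a_l,\qquad
 m(\nu_i\pm\nu_k)=\tfrac12|a_i-a_k|,\qquad
 m(\nu_l)=\tfrac12\min|a_h\pm a_i\pm a_k|. \tag{4.1}
\]
A T-wall of level \(j\) adds \(j\) to the corresponding \(a_l\). A P-wall replaces its pair \(a_i\ge a_k\) by \((a_i+j,|a_k-j|)\). The same two rules hold for \(n=5,6,7\) below.

\subsection*{Real roots containing \(D_4\)}
Call the family \emph{tame} if its odd roots contain an orthogonal basis of \(\fa\). For \(n=5\) we require this only for the span of \(D_4\). On that space \(\Y\) is the Yu set of the odd roots, by (Y1) and (Y2). Lemma~\ref{cube} gives \(|\beta(\nu)|<|\beta|^2\) for every weight \(\beta\) in that space.

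\begin{enumerate}
\item[\(n=8\).] All families are tame.
\item[\(n=7\).] There are \(56\) T-weights, with \(m=a/2\). The family is tame for odd \(a\), and is not good for even \(a\).
\item[\(n=6\).] The vector weights are P-weights with \(m=|a_1-a_2|/2\). The half-spin weights are T-weights with \(m=a_i/2\). The family is tame if both \(a_i\) are odd. The only other good families have \(a_1=a_2\) even, and \(\fs=B_5B_1\) or \(B_3B_3\).
\item[\(n=4\).] The P-weights form the three eight-dimensional representations \(8_i\) of \(D_4\). Here \(\mu\) may be singular. In a good family which is not tame, the odd roots are \(\pm x_i\pm x_k\) and the even ones are \(\pm x_i\pm y\), for \(i,k\le3\). The \emph{vector} weights \(\pm x_i,\pm y\) have \(m=0\), and the \emph{spin} weights have \(m\in\frac12+\mathbb Z\). By (Y3), \(\Y\cap\fa=\Y(B_3)\times(-1,1)\). We say that the family has \emph{type \(B_3B_1\)}. On \(\Y\), vector weights are less than \(1\) and spin weights are less than \(3/2\).
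\item[\(n=5\).] There is one more real root \(2t\), and \(a=(a_1,a_2,a_3)\). We have
\[
 m(8_i)=\tfrac12|a_k-a_l|,\qquad m(8_i\pm t)=\tfrac12a_i,\qquad
 m(t)=\tfrac12\min|a_1\pm a_2\pm a_3|. \tag{4.2}
\]
The root \(2t\) is odd exactly when \(\sum a_i\) is odd. The \(D_4\)-part is tame if the \(a_i\) have equal parity. It has type \(B_3B_1\) if two are equal and the third has the other parity. The family is good if one of these cases holds and either \(2t\) is odd or \(m(t)=0\). On \(\Y\) we then have \(|t|<1/2\) or \(|t|<1\), respectively.
\end{enumerate}

If one of these families is not good, the locus allowed by (L3) has codimension at least two or lies in \(t=0\). So when it occurs at a facet, (F) forces it to be good, unless \(t=0\) on that facet.

\begin{lemma}[cells satisfying (U)]\label{shape}
In a good family whose real roots contain \(D_4\), no wall meets \(\Y\), except when \(n=5\) and \(a=(1,1,2)\). Every cell satisfying \textup{(U)}, other than \(\Omega_-\), meets a mirror.
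\end{lemma}

\begin{proof}
Compare (2.1) with the bounds above and with Lemma~\ref{cube}. For \(B_5B_1\) and \(B_3B_3\), the half-spin weights are less than \(2\) by (Y3), and they have \(m\ge1\). For \(n=5\), a T-weight is bounded by \(1\) or \(3/2\) plus the bound on \(t\). By (4.2) this passes a wall only for the spin weights with \(a=(1,1,2)\). In all other families, (Y2) applies.

For \(a=(1,1,2)\), take \(x_1>x_2>x_3>0\) and \(y,t>0\). Put
\[
 s_1=x_1+x_2+x_3,\quad s_2=x_1+x_2-x_3,\quad s_3=x_1-x_2+x_3,\quad s_4=|x_1-x_2-x_3| .
\]
A cell in \(\Y\) is determined by a cell of (1.1) and a pair \((k,l)\) with
\[
 s_i+y+2t>3\iff i\le k,\qquad s_i-y+2t>3\iff i\le l. \tag{4.3}
\]
Here \(b=k+l\). We have \(l\le2\), since \(s_3<1\). The pair \((4,2)\) is impossible, since \(s_2+s_4<2\). Let \(k+l\) be even. If \(k=l\), the cell is invariant under \(y\mapsto-y\). If \(k,l\ne2\), it is invariant under \(x_2\leftrightarrow x_3\). If \((k,l)=(2,0)\) and \(x_1+x_2<1\), it is invariant under \(x_3\mapsto-x_3\). A convex cell invariant under a reflection meets its mirror. The remaining cell is
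\[
 \Omega_-:\qquad x_1,y,t<1,\qquad x_2+x_3<1<x_1+x_3,\qquad (k,l)=(2,0). \tag{4.4}
\]
It contains \((x;y,t)=(0.9,0.6,0.2;\,0.5,0.75)\).
\end{proof}

\section{Islands with orthogonal real roots}

Assume that the real roots are \(\pm2\nu_1,\dots,\pm2\nu_n\), with \(n\ge2\). This includes the second alternative of Proposition~\ref{red}(3). Call the coordinate \(i\) odd or even with \(2\nu_i\), and put \(r_i=1/2\) or \(1\) accordingly. It is \emph{far} on a cell if \(|\nu_i|>r_i\), and \emph{near} otherwise. The region where all coordinates are near is the \emph{box}.

Modulo \(1\), \(m(\beta)\) is the sum of the \(r_i\) for the coordinates occurring in \(\beta\). By (2.2), a complex wall of level \(j\) subtracts \(j/2\) from each of its terms \(\pm\nu_i\), and changes the parity of these coordinates by \(j\). A real wall deletes its coordinate.

Put \(i\) and \(k\) in one \emph{block} if \(m(\nu_i+\nu_k)=0\). In \(\Sigma\), an odd block has type \(C\), and an even block has type \(B\) or \(D\). In a good family of \(E_8\) there are at most two even blocks, because \(E_8\) has no Levi subsystem containing \(3A_2\).

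\begin{lemma}[the box]\label{box}
On \(\Y\) we have \(|\nu_i|<1\). If no T-weight has \(m=0\), then \(|\nu_i|<r_i\).
\end{lemma}

\begin{proof}
The first assertion is Lemma~\ref{cube}. Under the extra hypothesis, the component of \(\nu\) in the factor of \(\fl\) belonging to an odd block is in the span of the roots \(2\nu_i\) of that block. The roots of \(\fs\) in this span form factors of type \(C\). Apply (Y1) and (Y3).
\end{proof}

\begin{lemma}[cells in the box]\label{inbox}
Consider a good family in which no T-weight has \(m=0\). A cell in the box which is unitary or satisfies \textup{(U)} meets a mirror. For \(n=3\) in \(E_8\), it meets the mirror of an odd root or of a P-weight.
\end{lemma}

\begin{proof}
The only P-walls meeting the box are \(|\nu_i|+|\nu_k|=1\), within an even block. Suppose first that no T-wall is a facet. In an even block of size at least two, the coordinate whose absolute value is closest to \(1/2\) can be moved across \(1/2\) freely. So the two closest can be made equal in absolute value. If there is no such block, the cell contains \(0\).

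A T-wall meeting the box has either three even coordinates and \(m=1\), or two even coordinates and \(m=1/2\).

\emph{Three even coordinates, \(n=3\).} Some block has size at least two. The crossed P-walls are invariant under a signed transposition in a block, and so is the T-wall.

\emph{Four even coordinates.} By (4.1), goodness forces the \(a_i\) to be even and equal in pairs. A T-wall with \(m=1\) and level \(1\) or \(2\) leads to \((3,2,c,c)\) or \((4,2,c,c)\), with \(c\) even. Neither is good, so by (F) such a wall is not a facet of a unitary cell. By (Y3), it does not meet \(\Y\).

\emph{Two even coordinates.} Let \(f\) be the sum of their absolute values. The T-walls are \(f\pm z=3/2\), with \(z\) odd. If the two even coordinates share a block, the cell is invariant under a signed transposition. Otherwise no P-wall is crossed, so an even number of T-walls are crossed, by Lemma~\ref{par}(3) or by (U). If one coordinate \(z\) occurs, the cell is invariant under \(z\mapsto-z\). If two occur, they share a block by (4.1), and the cell is invariant under a signed transposition of them.

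\emph{Three even coordinates and one odd coordinate \(z\).} An even number of P-walls are crossed, and likewise for T-walls, by Lemma~\ref{par}(2) or by (U). We can therefore name the absolute values of the even coordinates \(x,y_1,y_2\), where \(y_1>y_2\) share a block and \(y_1+y_2<1\). Take \(z>0\). The crossed T-walls are \(x+y_1\pm z=3/2\), or the two walls \(x+y_i+z=3/2\), or none. So the cell is invariant under \(z\mapsto-z\) or \(y_1\leftrightarrow y_2\).
\end{proof}

In particular, no island here satisfies (U). Now let \(U\) be a unitary island. The family \(\Omega_+\) does not occur on its facets: it has the shortest regular \(\mu\) with \(n=4\), and no real root vanishes on it. So (F) and Lemma~\ref{box} give
\[
 |\nu_i'|<1\ \text{ on every facet},\qquad |\nu_i'|<r_i'\ \text{ on every ordinary facet}. \tag{5.1}
\]
The second inequality defines \emph{ordinary}; the other facets are called \emph{special}.

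At a special facet some T-weight acquires \(m=0\). Hence \(n=4\), and the facet is a P-wall of level \(\min(a_i,a_k)\). Undoing the singular Cayley transform gives a family with \(n=5\), on which one of the two involved coordinates becomes \(t\). The new real root is even, and some odd root exceeds \(1\). So the \(D_4\)-part has type \(B_3B_1\) and lies in the second cell of (1.1). Its coordinates come from the other three indices \(p,q,w\), where \(p,q\) are odd, \(a_p'=a_q'\not\equiv a_w'\pmod 2\), and \(|\nu_p'|>1/2\). The \(B_3\)-coordinates are \(\nu_p'\pm\nu_q'\) and \(\nu_w'\). Thus
\[
 |\nu_p'|+|\nu_q'|<1,\qquad \bigl||\nu_p'|+|\nu_w'|-1\bigr|<|\nu_q'| . \tag{5.2}
\]
At least one of \(p,q\) is not involved in the wall.

\begin{proposition}\label{orth}
The only possible unitary island with orthogonal real roots is \(\Omega_+\).
\end{proposition}

\begin{proof}
By Lemma~\ref{inbox} some coordinate is far. Take the far coordinates positive. By (5.1), an ordinary facet involves every far coordinate, and every facet involves every even far coordinate, always with a plus sign. Write \(e_i\) for the coordinate directions. As \(U\) is bounded, every direction is blocked by a facet.

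\smallskip
\emph{Case 1: two coordinates, say \(1\) and \(2\), are far.} The directions \(\pm(e_1-e_2)\) must be blocked by special facets. So \(n=4\) and some far coordinate is odd. By Lemma~\ref{par}(1) we may take \(1,2\) odd and in one block, with \(a_1=a_2=a\).

Such a special facet involves exactly one index \(u\in\{1,2\}\), and another index, say \(3\). The other member of \(\{1,2\}\) is \(p\). Since \(a+a_3\ne a\), we have \(q=4\). Thus \(a_4=a\), the coordinate \(4\) is near, and \(a_3\) is odd. If \(a\) were even, the coordinate \(3\) would belong to no root of \(\Sigma\). So \(a\) is odd, the level is odd, and \(2t\) is even at the wall. Goodness there requires \(a+a_3=2a\). All four coordinates are therefore in one block, and \(3\) is near by Lemma~\ref{par}(1). The facet has level \(a\), so (5.1) gives \(a=1\).

Order the coordinates so that \(\nu_1>\nu_2>1/2>\nu_3>\nu_4>0\). The two blocking facets have the form \(\nu_u\pm\nu_k=1\), where \(\{u,p\}=\{1,2\}\) and \(\{k,q\}=\{3,4\}\). By (5.2), each implies
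\[
 \nu_p+\nu_q<1,\qquad |\nu_1+\nu_2-\tfrac32|<\nu_q \tag{5.3}
\]
on \(U\). All crossed walls are then simple, and Lemma~\ref{par}(2) shows that even numbers of P-walls and of T-walls are crossed. Also \(\nu_2+\nu_4<1\).

If \(\nu_1-\nu_4>1\), then (5.3) leaves only the facet \(\nu_1-\nu_4=1\), and we need two. If both \(\nu_1+\nu_4\) and \(\nu_2+\nu_3\) exceed \(1\), it leaves none. So the crossed P-walls are exactly those of \(\nu_1+\nu_2\) and \(\nu_1+\nu_3\). Then \(\nu_1+\nu_2+\nu_3>3/2\), and (5.3) gives \(\nu_1+\nu_2-\nu_3<3/2\). Parity now forces \(|\nu_1+\nu_2-3/2|<\nu_4\). This is \(\Omega_+\).

\smallskip
\emph{Case 2: only \(1\) is far, and it is even.} By (5.1), no ordinary facet involves an odd coordinate \(q\). So \(\pm e_q\) would be blocked by \(\nu_1\pm\nu_q=c\), both of the same level, and \(U\) would meet \(\nu_q=0\). Hence all coordinates are even, and no facet is special.

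By (5.1), the complex facets have level \(2\). They are \(\nu_1+|\nu_k|=2\), with \(k\) in the block of \(1\), or \(\nu_1+|\nu_2|+|\nu_3|=3\). The latter requires \(n=3\), as shown in Lemma~\ref{inbox}. The walls \(|\nu_k|=1\) are not facets, so every \(|\nu_k|\) must be stopped before reaching \(1\). This leaves two possibilities. The first is \(1<\nu_1<2-\max|\nu_k|\), which is not a cell, since the wall \(\nu_1-\nu_2=1\) cuts it. The second, for \(n=3\) and up to signs, is
\[
 \nu_1<2,\qquad \nu_1+\nu_2>2,\qquad \nu_1+\nu_3>2,\qquad \nu_1+\nu_2+\nu_3<3 .
\]
This meets the mirror \(\nu_2=\nu_3\).

\smallskip
\emph{Case 3: only \(1\) is far, and it is odd.} By Lemma~\ref{par}(1), its factor of \(\fl\) contains an imaginary root. So \(\mu\) is singular and no facet is special. By (5.1), \(\nu_1<3/2\).

Suppose that there is no T-facet. For odd \(k\), the directions \(\pm e_k\) are blocked by \(\nu_1\pm\nu_k=1\), so \(U\) meets \(\nu_k=0\). If all \(k\ne1\) are even, they are blocked by \(\nu_1+|\nu_k|=3/2\). Then \(U\) contains points with all these \(\nu_k=0\), and such points lie on a mirror.

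So there is a T-facet and \(n=3\). We may assume that \(2\) is in the block of \(1\). By Proposition~\ref{red}(1), the \(D_4\)-part of \(\mu\) is \((p,q,0,0)\), with \(p\ge q\ge1\). Over \(\nu_1\pm\nu_2\), the value \(0\) occurs on two pairs of roots. Over \(\nu_i\pm\nu_3\), each of the values \((p\pm q)/2\) occurs on two pairs. T-facets have level \(1\). Take \(\nu_2>0\).

Let \(p>q\). At a T-facet, undoing the singular Cayley transforms gives a tame family with \(n=5\), so \(|\nu_1'|+|\nu_2'|<1\). Together with the equation of the facet, this shows that \(\nu_2\) occurs in it with a plus sign and that \(\nu_1-\nu_2<1<\nu_1+\nu_2\). The direction \(e_2-e_1\) can now be blocked only if \(3\) is even and \(\nu_1+|\nu_3|>3/2\). The direction \(e_2\) can be blocked only if \(\nu_1+\nu_2+|\nu_3|<2\). The crossed walls are then \(\nu_1=1/2\), \(\nu_1+\nu_2=1\) and \(\nu_1+|\nu_3|=3/2\), with \(d=1,2,2\). This contradicts Lemma~\ref{par}(3).

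Let \(p=q\), so that all three coordinates share a block. Take \(\nu_2>\nu_3>0\) and put \(v=\nu_1-1\). The P-walls are \(|v|=\nu_k\) and the T-walls are \(v\pm\nu_2\pm\nu_3=1/2\). The only cell invariant under neither \(\nu_3\mapsto-\nu_3\) nor \(\nu_2\leftrightarrow\nu_3\) is
\[
 \nu_3<v<\nu_2,\qquad v+\nu_2-\nu_3<\tfrac12<v+\nu_2+\nu_3 .
\]
On its facet \(v+\nu_2+\nu_3=1/2\), the algebra \(\fs\) is \(B_3B_3\) or \(D_3D_3\). In each factor the coordinates are \((v+\frac12,\frac12-\nu_2,\frac12-\nu_3)\). Exactly one sum of two of them exceeds \(1\). This contradicts (F) and (Y3).
\end{proof}

\section{Islands whose real roots contain \(D_4\)}

Let \(U\) be a unitary island in one of the remaining families. Choose a facet of least cost, on a wall \(H\) with weight \(\beta\). Let \(V\) be the component of \(\{\nu\in H:d(\phi_H(\nu))=0\}\) which contains this facet. A root or a mirror is called \emph{parallel} if its weight is orthogonal to \(\beta\).

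\begin{lemma}[sliding]\label{slide}
The set \(V\) meets no parallel mirror. If \(\beta\) is complex, then \(V\) has no facet on a wall \(\gamma=1\) with \(\gamma\) a parallel odd root, \(\gamma\ne\pm2t\).
\end{lemma}

\begin{proof}
We show that \(V\) is covered by closed facets of \(W(\Sigma)\)-translates of \(U\). Consider a ridge of our facet lying inside \(V\), and let \(H_2\) be the wall of the adjacent facet. Write \(H_1=H\). On the ridge, \(\pi(\phi_{H_1})\) is the generic constituent of \(I(\phi_{H_2})\). By (L2) and minimality, the two walls have equal cost and both parameters are generic on the ridge. We claim that a reflection of \(\Sigma\) exchanges the two walls.

Put \(\lambda^\pm=\nu\pm\mu\). A complex root gives a pole if it is a positive integer on both \(\lambda^+\) and \(\lambda^-\). Let \(\gamma_i,m_i,j_i\) be the data (2.2) of \(H_i\). A complex wall subtracts \(j_i\bar\gamma_i\) from \(\lambda^+\) and \(j_i\gamma_i\) from \(\lambda^-\). A real wall changes only \(\lambda^-\), in the same way.

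If both walls are real, they have equal level. Unless \(\langle\gamma_1,\gamma_2\rangle=1\), the root \(\gamma_2\) gives a pole for \(\phi_{H_1}\). So \(\gamma_1-\gamma_2\) is an odd root, as claimed.

Suppose that one wall is a real wall \(\alpha=c\) and the other is complex, with data \(\gamma,m,j\). The root \(\alpha\) gives a pole at the complex wall unless \(\langle\alpha,\gamma\rangle=1\) and \(c=j\). Then \(\bar\gamma\) gives a pole at the real wall unless \(m=0\). In that case the costs are \(j^2/2\) and \(j^2\), which differ.

Suppose that both walls are complex. Since \(\gamma_2\) gives no pole for \(\phi_{H_1}\), we have \(j_2\le j_1\). By symmetry \(j_1=j_2=j\). Moreover \(\langle\gamma_1,\gamma_2\rangle=1\), after replacing \(\gamma_2\) by \(\bar\gamma_2\) if necessary when \(m_2=0\). If the two weights have equal length, equality of costs gives \(m_1=m_2\). Then \(\gamma_1-\gamma_2\) vanishes on \(\mu\), and if it is real it is odd, as otherwise it gives a pole. Its restriction is the required root of \(\Sigma\). If the lengths differ, let \(H_1\) be the P-wall for the moment. Then \(m_2=m_1+j/4\). If \(\langle\gamma_2,\bar\gamma_1\rangle=0\), the root \(\gamma_2-\gamma_1\) gives a pole for \(\phi_{H_1}\). Otherwise its restriction is the half-root \(\pm t\), with value \(j/4\) on the ridge, and \(\pm2t\) gives a pole. This proves the claim.

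The two facets lie on the same side of the mirror through the ridge. So the reflected facet continues the first one inside \(H\). Repeating this covers \(V\).

Suppose that a parallel mirror meets \(V\). At a general point of the intersection, it either meets a translate of \(U\) or contains a ridge as above. The former is excluded. In the latter case the ridge lies on two mirrors, so its affine span contains \(0\), although \(0\notin H\).

Finally, let \(\beta\) and \(\gamma\) be as in the second assertion. By Section 4, their plane contains no weights other than their multiples. So a translate of \(U\) has a facet on \(\gamma=1\). Its cost is \(1/2\), which contradicts minimality.
\end{proof}

\begin{lemma}\label{cx}
Suppose that \(H\) is complex. Then \(n\ge5\), and the family at \(H\) has singular \(\mu\) or has \(n=5\) and \(a=(1,1,2)\).
\end{lemma}

\begin{proof}
Otherwise, by (F) and Lemma~\ref{shape}, \(V\) is a hyperplane section of a component of \(\Y\) for the family at \(H\). An alcove has no obtuse dihedral angles. So from any interior point one reaches a given facet by moving along its normal. By Lemma~\ref{slide}, it suffices to find a parallel odd root, other than \(\pm2t\), which defines a facet of the alcove.

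If the family at \(H\) is tame, the alcove of its odd roots has four mutually orthogonal facet roots. For \(n=5\), take them in \(D_4\). As \(|\beta|^2\le3/2\), one of them is parallel.

If the family is not tame, it has a factor \(B_3\) or \(B_5\). An alcove of that factor has two facet roots \(x_i\pm x_k\). When \(\beta\) restricts to a spin weight, one of these is parallel. This covers \(n=6\), because a P-wall produces unequal \(a_i\) and hence a tame family.

There remains type \(B_3B_1\), with \(\beta\) restricting to a vector weight. If that weight is \(\pm y\), use a long-root mirror of \(B_3\), by (Y2). If it is \(\pm x_i\), use the mirror \(y=0\). This is a mirror of the original family too. Indeed, a T-wall does not change \(m(y)\). For a P-wall, \(m(\beta)=\beta(\nu')\) is an integer less than \(1\).
\end{proof}

\begin{proposition}\label{big}
There is no unitary island whose real roots contain \(D_4\).
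\end{proposition}

\begin{proof}
\emph{The cases \(n\ne5\).} A complex wall can lead to singular \(\mu\) only for \(n=4\) or \(6\). For \(n=6\) it leads to \((a_1+a_2,0)\). This lies in a family with \(n=7\) and even \(a\), which (F) excludes. By Lemma~\ref{cx}, \(H\) is therefore real, and \(V\) is a whole unitary cell of the family at \(H\).

For \(n=6,7,8\), Lemma~\ref{shape} and (Y2) show that \(V\) meets the mirror of an odd root, with one possible exception. The exception is \(n=6\), \(a=(1,1)\), level \(2\), where the mirror may be that of a vector weight. In all cases it is a parallel mirror of the original family. For \(n=4\), Lemmas~\ref{box} and \ref{inbox} give the mirror of an odd root or of a P-weight, which is again a parallel mirror. This contradicts Lemma~\ref{slide}.

\smallskip
\emph{Reduction for \(n=5\).} The hyperplane \(t=0\) is a mirror, so we take \(t>0\). The wall \(H\) is not a wall of \(t\), since \(V\) would then meet the mirror of an odd root of \(D_4\).

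Suppose that a wall of \(t\) is crossed. By Lemma~\ref{par}(1), \(2t\) is even and \(t>1\). By (F) and Lemma~\ref{cube}, every facet involves \(t\). A T-facet has level at least \(2\), because level \(1\) makes \(2t\) odd and leaves \(t'>1/2\). This contradicts Lemma~\ref{cx}.

So no wall of \(t\) is crossed, and \(U\) has a T-facet separating it from \(t=0\). Write it as \(s+\varepsilon t=m+j\), with \(s\in8_i\) and \(\varepsilon=\pm1\). The family there is good, and
\[
 s(\nu')=m-\varepsilon t,\qquad |t'|=|\varepsilon t-j/2| . \tag{6.1}
\]
If \(2t\) is odd, the bounds on \(t'\) force \(j=1\). By (4.2), both families are good only when \(a=(c,c,2c-1)\) and \(i=3\). If \(2t\) is even, the bounds force \(j\le2\), and \(j=2\) never gives a good family. For \(j=1\), either \(a=(1,1,2)\), or \(a=(c,c,2c)\) and \(i=3\). When \(i=3\) in these cases, \(s(\nu')<1\), and (6.1) gives \(c=1\). Hence \(a=(1,1,1)\) or \((1,1,2)\).

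\smallskip
\emph{The case \(a=(1,1,1)\).} Here \(\fs=F_4A_1\) or \(C_4A_1\), and the facet just found has cost \(3/2\). So \(H\) has level \(1\). It is not a P-wall, since that leads to a family with \(n=6\) and \(a=(2,1)\), which is not good.

Suppose that \(H\) is a real wall \(2\nu_0=1\). The family there has \(a=(1,1,1,1)\). Its coordinates are \(t\) and the halves of three roots orthogonal to \(2\nu_0\). By (F), \(V\) is the box or \(\Omega_+\), and the box meets a parallel mirror. On \(\Omega_+\), the coordinate \(t\) is \(\nu_3\) or \(\nu_4\), up to sign. If \(t=\nu_3\), exactly three P-walls are crossed on \(U\), those of \(\nu_0+\nu_1\), \(\nu_0+\nu_2\) and \(\nu_1+\nu_2\). If \(t=\nu_4\), exactly one T-wall is crossed, that of \(\nu_1+\nu_2+t\). All crossed walls are simple, and the P-walls and the T-walls concerned form one orbit each. Both cases contradict Lemma~\ref{par}(2).

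Suppose that \(H\) is a T-wall. Then \(V\) is the section of a unitary cell (4.3) by \(t=y\) or by \(t=x_i\). Every mirror of \(B_3B_1\) orthogonal to \(y\), respectively \(x_i\), is a parallel mirror of the original family. We use the symmetries listed in Lemma~\ref{shape}. If \(t=y\), then \(l=0\), and the cell is invariant under a reflection of \(B_3\). Let \(t=x_i\). If \(k=l\), use \(y\mapsto-y\). If \(k\ge3\), then \(s_3+2x_i>2>s_1\) forces \(i=1\); use \(x_2\leftrightarrow x_3\). If \((k,l)=(2,0)\), then \(x_1+x_2<1\) and \(x_i>1/2\), so \(i=1\); use \(x_3\mapsto-x_3\). Each case contradicts Lemma~\ref{slide}.

\smallskip
\emph{The case \(a=(1,1,2)\).} Take \(x_1>x_2>x_3>0\) and \(y>0\). The facet (6.1) has \(s\) either a spin weight, with cost \(3/2\), or a vector weight, with a tame family at the wall. In both cases the bounds of Section 4 show that on \(U\) the vector weights are less than \(2\) and the spin weights are less than \(5/2\). So all crossed walls are simple.

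The walls \(x_i=1\) and \(y=1\) both have cost \(1\). They lead to \(\fs=B_3B_3\) and \(B_5B_1\), respectively. Lemma~\ref{par}(2) therefore gives three conclusions: an even number of odd roots exceed \(1\); \(y<1\); and zero or two of the \(x_i\) exceed \(1\).

Suppose that \(x_2>1>x_3\). Then \(x_1-x_3>1\) by parity. The weight \(s\) is a spin weight, since otherwise tameness would leave at most one \(x_i\) above \(1\). So \(H\) has cost at most \(3/2\). By Lemma~\ref{cube} it is not orthogonal to \(x_1+x_2\), which exceeds \(2\). It is not \(x_i-x_3=1\), by Lemma~\ref{box} applied to \(x_i+x_3>1\). It is not a T-wall, by Lemma~\ref{cx}. Thus \(H\) is \(x_2=1\). There the two \(B_3\)-factors have coordinates
\[
 \bigl(\tfrac12(A+y),\ \tfrac12(A-y),\ t\bigr),\qquad A=x_1\pm x_3>1 .
\]
By (1.1), both triples lie in the same component of \(\Y(B_3)\). So \(V\) is invariant under \(x_3\mapsto-x_3\), contrary to Lemma~\ref{slide}.

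Hence all \(x_i<1\), and \(\nu\in\Y\). By Lemma~\ref{par}(3), \(b\) is even. Thus \(U=\Omega_-\), by Lemma~\ref{shape}. Decreasing \(x_3\) in \(\Omega_-\) leads to the facet \(x_1+x_3=1\). The family there has real roots \(4A_1\) and \(a=(1,1,2,1)\), with coordinates
\[
 z=\tfrac12(x_1-x_3),\qquad w_\pm=\tfrac12(x_2\pm y),\qquad t .
\]
By (4.3), the only T-weight exceeding \(3/2\) is \(w_++t+z=\frac12(s_2+y)+t\). So \(b=1\) there, which contradicts (F).
\end{proof}

\section{The unitarity of \(\Omega_+\)}

We work in the family \(a=(1,1,1,1)\). By (2.1), no wall meets \(\Omega_+\). For a cell \(C\), let \(N(C)\) be the \(K\)-character of the negative part of its form. Across the facet \(H:\nu_1+\nu_3=1\) of \(\Omega_+\) lies the cell \(C\) whose crossed walls are
\[
 2\nu_1=1,\qquad 2\nu_2=1,\qquad \nu_1+\nu_2=1,\qquad
 \nu_1+\nu_2+\nu_3=\tfrac32,\qquad \nu_1+\nu_2+\nu_4=\tfrac32 .
\]
Let \(T\) be the \(K\)-character of the kernel at a wall \(\pm\nu_i\pm\nu_k=1\). These walls are simple and conjugate.

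The cell \(C\) contains the point \((0.72,0.72,0.2,0.2)\). There the module is unitarily induced from the Levi subgroup whose only weights are \(\pm(\nu_1+\nu_2)\) and \(\pm(\nu_3+\nu_4)\). In that subgroup the only crossed wall is \(\nu_1+\nu_2=1\). Hence
\[
 N(C)=T. \tag{7.1}
\]

On the common facet of \(C\) and \(\Omega_+\), the parameter \(\phi_H\) lies in the family \((1,1,2)\). Put \(w=\nu_1-1/2=1/2-\nu_3\). Its \(B_3\)-coordinates are \(\nu_2+\nu_4\), \(\nu_2-\nu_4\) and \(w\), and \(y=t=w\). The inequalities defining \(\Omega_+\) place it in the second cell of (1.1). Moreover,
\[
 s_1+y+2t=2(\nu_2+2w)<2(\tfrac32+\nu_4-\nu_3)<3 .
\]
So \((k,l)=(0,0)\). This cell meets the mirror \(y=0\), and \(\pi(\phi_H)\) is unitary by Proposition~\ref{red}. At a general point \(\nu'\) is regular for the centralizer, and the Levi subgroups of \(E_8\) have connected center. The packet of \(\phi_H\) is therefore a singleton. Thus the kernel at \(H\) is \(\pi(\phi_H)\), and its Jantzen form is definite. From (7.1) we obtain
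\[
 N(\Omega_+)=0\quad\text{or}\quad N(\Omega_+)=2T. \tag{7.2}
\]

The \(K\)-character of the standard module is \(J+T\), where \(J\) is that of the Langlands quotient on \(H\). The second alternative in (7.2) would give \(T\le J\). But the kernel is generic and the Langlands quotient is not, so \(J\) has strictly smaller growth than \(T\) \cite{Ko,V1}. Hence \(N(\Omega_+)=0\).

On \(\Omega_+\) we have \(2\nu_1>1\), so (U) fails. The cell is therefore not a counterexample to Theorem A, and neither is \(\Omega_-\), by Proposition~\ref{big}. Lemmas~\ref{one}, \ref{shape}, \ref{box} and \ref{inbox}, with Propositions~\ref{orth} and \ref{big}, exclude every other island. This proves Theorem A.

Finally, suppose that a member of \(\Omega_+\) were unitarily induced from a proper parabolic subgroup. The inducing representation would be generic. By (L3), some element of \(W(\fs)\) with a nonzero fixed space would send \(\nu\) to \(-\nu\). This is impossible, because \(\nu\) is regular for \(\mathfrak{sp}_8\). Theorem B follows.

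\section{Consequences}

The first consequence is a bound on exponents, uniform over all simply-laced groups.

\begin{corollary}[bound on exponents]
Let \(\pi(\phi)\) be generic and unitary, for \(G\) as in Theorem A. Then every eigenvalue of \(\nu\) on the centralizer of \(\phi_0(\mathbb C^\times)\) in \(\fg\) has absolute value less than \(2\).
\end{corollary}

\begin{proof}
When (U) holds, this is Lemma~\ref{cube}. On \(\Omega_+\) the eigenvalues are \(0\), \(\pm2\nu_i\) and \(\pm\nu_i\pm\nu_k\), and all \(|\nu_i|<1\).
\end{proof}

\begin{corollary}[integrality implies temperedness]
For \(G\) as in Theorem A, a generic unitary representation with integral infinitesimal character is tempered.
\end{corollary}

\begin{proof}
The roots of \(\fs\) are restrictions of roots vanishing on \(\mu\), so they take integer values on \(\nu\). These values are less than \(2\) in absolute value, and \(\pm1\) is excluded by genericity. Hence \(\nu\) is central in \(\fs\), and (L3) gives \(\nu=0\).
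\end{proof}

\end{document}
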